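\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\Q{\mathbb{Q}}
\def\cC{\mathcal{C}}
\def\cG{\mathcal{G}}
\def\cI{\mathcal{I}}
\def\cK{\mathcal{K}}
\def\dd{\mathsf{d}}
\def\p{\partial}
\def\de{\delta}
\def\wto{\rightharpoonup}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\rank}{rank}

\title[On $C^1$-superpositions]{On superpositions of $C^1$-functions of two variables\\ and their regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
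We show that a real analytic function which is a finite superposition of $C^1$-functions of two variables is, near each point of a dense open set, a superposition of real analytic functions of two variables with the same scheme. Thus the $C^1$-version and the analytic version of Hilbert's thirteenth problem have the same local answer for every individual function, including the root of the equation of degree seven. More generally, we prove that a $C^1$-solution of a system of polynomial equations with analytic coefficients and of conditions $\rank (du_a)_{a\in A}\le r$, $r\le 2$, can be approximated by analytic solutions on suitable open sets. As applications we obtain Kolmogorov's conjecture on smooth superpositions, and we determine the order of the number of $C^1$-functions needed to represent a generic polynomial.
\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a function on an open subset of $\R^n$. A \emph{superposition} representing $F$ is a sequence of functions
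\begin{equation}\label{eq:scheme}
 u_i=x_i \quad (i\le n),\qquad u_k=g_k(u_{a(k)},u_{b(k)})\quad (n<k\le N),\qquad u_N=F,
\end{equation}
where $a(k),b(k)<k$. Its \emph{scheme} consists of these indices and of a list of those $g_k$ which are required to be the addition. Functions of one variable correspond to $a(k)=b(k)$.

In his thirteenth problem Hilbert \cite{Hilbert} asked whether the root $z$ of
\begin{equation}\label{eq:septic}
 z^7+x_1z^3+x_2z^2+x_3z+1=0
\end{equation}
is such a superposition. The regularity of the $g_k$ is decisive. By the work of Kolmogorov \cite{Kolmogorov} and Arnold \cite{Arnold}, a single scheme with continuous $g_k$ represents all continuous functions on a cube. If the $g_k$ are analytic, then $F$ satisfies algebraic differential equations which depend only on the scheme; see \cite{Hilbert}, \cite{Ostrowski}, and \cite{Beloshapka} for the resulting theory of analytic complexity.

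Much less is known for $g_k$ of class $C^1$, since then \eqref{eq:scheme} can be differentiated only once. Vitushkin's theorem \cite{Vitushkin54} produces non-representable functions of finite smoothness. It says nothing about analytic $F$. Kolmogorov conjectured that some analytic function of three variables is not a superposition of $C^1$-functions of two variables, and that some analytic function of two variables is not a superposition of $C^1$-functions of one variable and addition; cf.\ \cite{VitushkinHenkin}, \cite{Vitushkin04}. The classical results in this direction concern \emph{linear} superpositions $\sum_j p_j\cdot (g_j\circ q_j)$ with $p_j$ and $q_j$ fixed in advance. Vitushkin \cite{Vitushkin64} and Henkin \cite{Henkin} treated $q_j\in C^1(\R^2,\R)$, and Fridman \cite{Fridman72} treated $q_j\in C^2(\R^3,\R^2)$ and $p_j=1$.

These are questions about the existence of a non-representable function. For a \emph{given} function, such as the root of \eqref{eq:septic}, which satisfies many differential equations, one needs to know whether $C^1$-functions can ever achieve more than analytic ones. We prove that they cannot (Theorem \ref{thm:scheme}):
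\begin{quote}
\emph{If a real analytic function is represented by \eqref{eq:scheme} with $g_k$ of class $C^1$, then near each point of a dense open set it is represented by the same scheme with real analytic $g_k$.}
\end{quote}
Every local lower bound for analytic superpositions is therefore a lower bound for $C^1$-superpositions. In particular:
\begin{enumerate}
 \item An analytic branch of the root of \eqref{eq:septic} is a $C^1$-superposition on some open set if and only if it is an analytic superposition on some open set. We do not decide whether this is the case.
 \item The number of $C^1$-functions of two variables needed for a generic polynomial of degree $d$ in $n\ge 3$ variables is of order $d^{n-2}$ (Corollary \ref{cor:polynomial}).
 \item Both parts of Kolmogorov's conjecture hold (Corollary \ref{cor:Kolmogorov}).
\end{enumerate}
The result is a special case of an approximation theorem for implicit systems, Theorem \ref{thm:main}. Unknown functions of three or more variables are not covered by our proof.

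The functions $g_k$ themselves need not be better than $C^1$, since intermediate results can be reparameterized at will. We study instead the linear dependencies which the chain rule imposes on their first derivatives. Borrowing a word from the theory of frameworks, we call them \emph{stresses}. The main analytic result, Theorem \ref{thm:stress}, says that continuous stresses become $C^1$ after a correction by functions of one variable. Hence they can be differentiated, and their derivatives are again continuous stresses. This leads to a formal solution and then to an analytic one.

Several ingredients go back to earlier work. Gaining regularity by averaging a functional equation over a free parameter is a standard method; see \cite{Aczel}, \cite{Jarai}. Finiteness of the null spaces of linear superpositions is studied in \cite{VitushkinHenkin} and \cite{Fridman70}. We also use Bony's invariance argument \cite{Bony} and Abel's method of eliminating unknown functions by differentiation; cf.\ \cite{PereiraPirio}.

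Section \ref{sec:prelim} collects the tools. Foliations of codimension one are studied in Section \ref{sec:one}, and those of codimension two in Section \ref{sec:two}, which contains the regularity theorem for stresses. In Section \ref{sec:analytic} we construct the analytic solutions and give the applications.

\section{Definitions and preliminary results}\label{sec:prelim}

\subsection{Conventions}
To \emph{shrink} an open set $X$ means to replace it by a non-empty open subset. The phrases ``on some open set'' and ``on every open set'' refer to non-empty sets. After shrinking, a continuous matrix has constant rank, and a continuous map into a finite union of locally closed sets takes values in one of them. \emph{Generic} means outside a meagre set; the theorems of Baire and Kuratowski--Ulam are used without comment. Submersions are of class $C^1$. A \emph{piece} of a fiber is a non-empty relatively open subset.

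\subsection{Spans along fibers}

\begin{lemma}\label{lem:span}
Let $\pi$ be a submersion on $X$ and let $M(x)\subseteq\R^m$ be the span of finitely many continuous vector functions. After shrinking $X$ there is a continuous vector bundle $V$ on $\pi(X)$ such that $M(x)\subseteq V(\pi(x))$ and, for generic $y$, the spaces $M(x)$ with $x$ in any given piece of $\pi^{-1}(y)$ span $V(y)$. If the vector functions are $C^1$, then so is $V$.
\end{lemma}

\begin{proof}
For open $O$ let $d(O)$ be the maximum over $y$ of the dimension of the sum of the $M(x)$, $x\in O\cap\pi^{-1}(y)$. Shrink $X$ so that $d(O)=d$ for all $O$. Choose $d$ independent values of the vector functions on one fiber, and move their base points along local sections of $\pi$. On nearby fibers they remain independent, and by maximality their span $V(y)$ contains every $M(x)$. Restrict to these fibers. For each $O$, the set of $y$ for which $O\cap\pi^{-1}(y)$ yields all of $V(y)$ is open and dense in $\pi(O)$. Let $O$ run through a countable base.
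\end{proof}

A finite tuple $(x_a)$ in $\pi^{-1}(y)$ is called \emph{spanning} if $\sum_a M(x_a)=V(y)$. We have:
\begin{itemize}
 \item[(S1)] A tuple which lies in one fiber and is close to a spanning tuple is spanning.
 \item[(S2)] Every piece of a generic fiber contains a spanning tuple.
\end{itemize}

\subsection{Propagation along fibers}

\begin{lemma}[{cf.\ \cite{Bony}}]\label{lem:Bony}
Let finitely many submersions $\pi_j$ on $O$ be given, and let $Z_j\subseteq O$ be an open union of fibers of $\pi_j$. Suppose that each $Z_j$ is dense in $\bigcap_{k\ne j}Z_k$. Let $Z^*$ be the interior of the closure of $\bigcap_j Z_j$ in $O$. Let $t$ be a submersion or a constant, and suppose that a covector which is conormal to the fibers of two of the $\pi_j$ is always conormal to the fiber of $t$. Then $Z^*$ is a union of connected components of fibers of $t$.
\end{lemma}

\begin{proof}
Let $x$ be a boundary point of a $C^1$-domain $W\subseteq Z^*$, with conormal $\xi$. If $\xi$ is not conormal to the fiber of $\pi_k$, then all fibers of $\pi_k$ near $x$ meet $W$, so $Z_k$ is dense near $x$. If this is so for all $k$ with at most one exception, then $x\in Z^*$.

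Now use local coordinates in which $t$ is linear, and put $A=O\setminus Z^*$. If $x\in A$ is a nearest point to $z$, then $z-x$ is orthogonal to $\ker t$, by the first paragraph. Hence the squared distance to $A$ has non-positive upper Dini derivative in all directions of $\ker t$. So $A$ meets each fiber of $t$ in a relatively open and closed set.
\end{proof}

\subsection{Difference quotients}
The parameter $\de$ runs through $1,\frac12,\frac13,\ldots$, and all limits and estimates $O(\cdot)$ are taken along a fixed free ultrafilter. Thus bounded sequences in $L^\infty$ have weak$^*$ limits, indicated by $\wto$. A \emph{scale} is a sequence $\mu=\mu(\de)\ge\de$; we put $\lambda=\lim\de/\mu$. Let
\[
 \osc_\de(f,K)=\sup\{|f(y')-f(y)| : y,y'\in K,\ |y-y'|\le\de\}.
\]
A continuous function $f$ is \emph{tame} at $y$ if $\osc_\de(f,K)=O(\mu)$ for some neighborhood $K$ of $y$.

\begin{definition}
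A \emph{motion} of a $C^1$-map $\phi$ is a pair of sequences $\phi_\de,\phi'_\de$ converging to $\phi$ in $C^1$ such that $(\phi'_\de-\phi_\de)/\de$ converges uniformly to some $h$. Its \emph{velocity} is $\lambda h$. Points are regarded as maps on a one-point domain. We write
\[
 \Delta f=(f\circ\phi'_\de-f\circ\phi_\de)/\mu .
\]
We say that $f$ is \emph{determinate} for a class of motions of $\phi$ if $\Delta f$ is bounded for each of them and its weak$^*$ limit depends only on the velocity.
\end{definition}

These notions are local. Our classes always contain the constant motion, so the limit is zero if $\lambda=0$. Composition with a $C^1$-map takes motions to motions, and the new velocity is determined by the old one.

\begin{lemma}\label{lem:weak}
Consider a motion of a submersion $\phi$.
\begin{enumerate}
 \item If $g_\de$ is bounded and $g_\de\wto g$, then $g_\de\circ\phi_\de\wto g\circ\phi$.
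 \item If $f$ is tame on the image of $\phi$, then $\lambda f$ is locally Lipschitz and $\Delta f\wto (D(\lambda f)\circ\phi)\,h$. In particular, $f$ is determinate. The same formula holds if in $\Delta f$ we replace $f$ by functions $f_\de$ which converge uniformly to $f$ and satisfy $\osc_\de f_\de=O(\mu)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By adding coordinates we may assume that $\phi$ is a diffeomorphism. The push-forwards under $\phi_\de$ of a continuous test density converge uniformly, which gives (1).

For (2) let $f^\flat$ be a mollification of $f_\de$ at scale $\de$ and put $f^\sharp=f_\de-f^\flat$. Then
\begin{equation}\label{eq:split}
 f^\sharp=O(\mu),\qquad Df^\flat=O(\mu/\de),\qquad (\de/\mu)Df^\flat\wto D(\lambda f).
\end{equation}
By (1), the two compositions of $f^\sharp/\mu$ have the same weak$^*$ limit, so $\Delta f^\sharp\wto0$. For $\Delta f^\flat$ use the fundamental theorem of calculus and apply (1) to $(1-\tau)\phi_\de+\tau\phi'_\de$, uniformly in $\tau\in[0,1]$.
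\end{proof}

\begin{lemma}\label{lem:criterion}
Let $a_j$ be finitely many continuous maps on compact sets $K_j$, and let $\mu=\de+\max_j\osc_\de(a_j,K_j)$. If each $a_j$ is determinate for the motions of points within $K_j$, then $a_j$ is $C^1$ on $\Int K_j$.
\end{lemma}

\begin{proof}
Pairs of points at which the maximum is attained form a motion. If $\lambda=0$, then $|\Delta a_j|\to1$ for this motion, contrary to determinacy. So $\lambda>0$. For $y\in\Int K_j$ and a vector $e$, the limit of $(a_j(y_\de+\de e)-a_j(y_\de))/\de$ is then the same for all $y_\de\to y$. By a diagonal argument this limit is continuous in $y$, and the convergence is locally uniform. Hence the distributional derivatives of $a_j$ are continuous.
\end{proof}

\subsection{Coupled systems}
Let submersions $\pi_j$ on $X$ be given, each with a class of spanning tuples satisfying (S1) and (S2). Continuous maps $a_j$ on $\pi_j(X)$ are \emph{coupled} if, in a neighborhood of each spanning tuple $(x_a)$ of $\pi_j$, we have an identity
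\begin{equation}\label{eq:coupled}
 a_j(y)=\Gamma\big((z(x_a))_a,\ (a_k(\pi_k(x_a)))_{a,\,k\ne j}\big),\qquad y=\pi_j(x_a),
\end{equation}
with $\Gamma$ smooth and $z$ of class $C^1$. We say that $a_k$ is tame at $x\in X$ if it is tame at $\pi_k(x)$. Choose local $C^1$-parameterizations $\chi_a(y,\sigma)$ of $X$ around $x_a$ with $\pi_j\chi_a(y,\sigma)=y$.

\begin{lemma}\label{lem:average}
If all $a_k$, $k\ne j$, are tame at all $x_a$, then $a_j$ is tame at $y$. Moreover, $a_j$ is determinate for a class of motions of a map $\phi$ with values near $y$, provided that each $a_k$, $k\ne j$, is determinate for the induced motions of the maps $(\tau,\sigma)\mapsto\pi_k\chi_a(\phi(\tau),\sigma)$.
\end{lemma}

\begin{proof}
The first assertion is clear. By \eqref{eq:coupled}, $\Delta a_j$ is a linear combination of the $\Delta z$ and $\Delta a_k$, with coefficients converging uniformly to derivatives of $\Gamma$. Take weak$^*$ limits in $(\tau,\sigma)$ and note that $\Delta a_j$ does not depend on $\sigma$.
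\end{proof}

\section{Foliations of codimension one}\label{sec:one}

In this section $s_1,\dots,s_p$ are real-valued submersions on a connected $C^1$-manifold $\Lambda$, with pairwise independent differentials at every point.

\subsection{Traps}
Suppose that each $s_j$ has a class of spanning tuples satisfying (S1). Given sets $P_k\subseteq\R$, we say that a tuple in a fiber of $s_j$ lies \emph{over} $P$ if $s_k(x_a)\in\Int P_k$ for all $a$ and all $k\ne j$.

\begin{definition}
A \emph{trap} in an open set $\Lambda'\subseteq\Lambda$ is a family $P=(P_j)$ of finite unions of non-degenerate compact intervals such that, for each $j$ and $s\in P_j$, the set $\Lambda'\cap s_j^{-1}(s)$ contains a spanning tuple over $P$.
\end{definition}

We shall consider linear equations
\begin{equation}\label{eq:linear}
 \sum_j C_j(x)\,w_j(s_j(x))=0
\end{equation}
with continuous matrices $C_j$ such that the $C_j(x_a)$ have no common kernel whenever $(x_a)$ is spanning for $s_j$. A \emph{solution on the trap} is a family $w_j\in L^\infty(P_j)$ which satisfies \eqref{eq:linear} almost everywhere on $\Lambda'\cap\bigcap_j s_j^{-1}(\Int P_j)$.

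\begin{lemma}\label{lem:finite}
The solutions on a trap are continuous and form a finite dimensional space. This space does not change if $\Lambda'$ is replaced by a sufficiently large relatively compact open subset.

Suppose that $\Lambda$ is a level set $\{t=c\}$ of a submersion and that the data, including $\Lambda'$ and \emph{(S1)}, come from the ambient space. Then a trap remains a trap for nearby $c$, and the dimension is upper semicontinuous in $c$. Where it is locally constant, there is locally a basis which is continuous in $(c,s)$.
\end{lemma}

\begin{proof}
Solve \eqref{eq:linear} for $w_j(s)$ at a spanning tuple over $P$, and average over small displacements of the tuple in its fiber. For $k\ne j$ the function $s_k$ is a coordinate on this fiber. So locally $w_j(s)=\sum_{k\ne j}\int K_{jk}(c,s,s')w_k(s')\,ds'$ with continuous kernels. Hence bounded sets of solutions are equicontinuous, locally uniformly in $c$, and their limits are solutions. All assertions follow from this and (S1).
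\end{proof}

\begin{lemma}\label{lem:trap}
Assume \emph{(S2)}, and let $D$ be a small ball around a generic point. A continuous solution of \eqref{eq:linear} on $\Lambda$ which vanishes on $D$ is zero. Moreover, there is a trap $P$ with the same uniqueness property such that $\Int P_j$ contains $s_j(\overline D)$ and finitely many prescribed values whose fibers contain spanning tuples.
\end{lemma}

\begin{proof}
All fibers meeting $\overline D$ contain spanning tuples. Put $Z_j^0=s_j(D)$. Let $Z_j^{m+1}$ consist of $Z_j^0$ and of the values whose fibers contain a spanning tuple over $Z^m$. These open sets increase to sets $Z_j$, and a solution which vanishes on $D$ vanishes on them. By (S2) and Lemma \ref{lem:Bony}, with $t$ constant, $Z_j$ is dense in $s_j(\Lambda)$. This proves the first assertion.

Every spanning tuple can now be moved inside its fiber so as to lie over $Z$. Let $K_j$ be a small compact neighborhood of $s_j(\overline D)$ and the prescribed values. By compactness, its points have spanning tuples over some compact $K^m\subseteq Z^m$. Likewise the points of $K^m\setminus Z^0$ have spanning tuples over some compact $K^{m-1}\subseteq Z^{m-1}$, and so on. We may take all these sets to be finite unions of intervals. Their union is the required trap.
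\end{proof}

The next lemma does not use (S2). This will allow us to apply it on level sets which are not generic.

\begin{lemma}\label{lem:refine}
Let $P$ be a trap in $\Lambda$ and let $\Lambda'\subseteq\Lambda$ be open and dense. Let $P'_j$ be the set of $s\in\Int P_j$ whose fiber contains a spanning tuple in $\Lambda'$ over $P$. Then $P_j'$ is open and dense in $P_j$. Every compact part of $P'$ lies in the interior of a trap $T\subseteq P$ in $\Lambda'$ such that restriction from $P$ to $T$ is a bijection between the spaces of solutions. Connectedness of $\Lambda$ is not needed.
\end{lemma}

\begin{proof}
A tuple can be moved slightly inside its fiber so as to lie over any prescribed dense open sets. For a dense open set of nearby fibers it can also be moved into $\Lambda'$. It follows that $P'$ is open and dense, and that there are compact sets $K_k\subseteq P'_k$ such that every $s\in P_j$ has a spanning tuple over $K$. The set $P''_j\subseteq P'_j$ of values for which such a tuple exists in $\Lambda'$ is open and dense.

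Let $C$ be compact, $K\subseteq C\subseteq P'$. The points of $C$ have spanning tuples in $\Lambda'$ over some compact $C''\subseteq P''$. If we use finite unions of intervals, $C\cup C''$ is a trap in $\Lambda'$, and a solution on it is determined by its values on $K$. Choose an increasing sequence of such traps whose interiors exhaust $P'$. Their solution spaces decrease and hence stabilize. So, for a late member $T$ of the sequence, each solution on $T$ extends to $P'$. By continuity it satisfies \eqref{eq:linear} wherever all $s_j$ lie in $P'_j$. The tuples over $K$ now extend it continuously to $P$, and by density the extension is a solution. The same tuples show that the extension is unique.
\end{proof}

\subsection{Multilinear relations}

\begin{proposition}\label{prop:multilinear}
Let $B(x)$ be a $C^1$-family of multilinear maps and let $\Psi_j$ be continuous vector functions with $B(x)(\Psi_1(s_1(x)),\dots,\Psi_p(s_p(x)))=0$. After shrinking $\Lambda$ there are $C^1$-families of subspaces $S_j(s)\ni\Psi_j(s)$ such that $B(x)$ vanishes on $\prod_j S_j(s_j(x))$.
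\end{proposition}

\begin{proof}
Among all \emph{continuous} families with these properties, on all open subsets, choose one with $\sum_j\dim S_j$ maximal. Let $M_j(x)$ be spanned by the components of $B(x)(v_1,\dots,\cdot,\dots,v_p)$ with $v_k\in S_k$, and let $V_j$ be given by Lemma \ref{lem:span}. By maximality, $S_j$ is the annihilator of $V_j$. Hence the coordinates $a_j$ of $S_j$ in a chart of the Grassmannian are coupled. Take a trap $P$ from Lemma \ref{lem:trap} and the scale of Lemma \ref{lem:criterion} with $K_j=P_j$. Then $a_k$ is tame on $\Int P_k$, and $s_k$ is a submersion on the fibers of $s_j$ for $k\ne j$. By Lemmas \ref{lem:weak} and \ref{lem:average}, $a_j$ is determinate at every point of $P_j$. So it is $C^1$ on $s_j(D)$.
\end{proof}

\subsection{A bound for the rank}
Let $A_j(s)$ be continuous matrices of size $m\times d_j$. If $\sum_k A_k(s_k(x))c_k=0$, we call the vectors $A_j(s_j(x))c_j\in\R^m$ \emph{components} at $x$.

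\begin{proposition}\label{prop:rank}
There is a number $N(d)$, depending only on $d=(d_1,\dots,d_p)$, such that the components at the points of some open set span a space of dimension at most $N(d)$.
\end{proposition}

\begin{proof}
Suppose that on every open set the components span a space of dimension greater than $N$. We first show that there are $C^1$-matrices of the same sizes with this property.

We may assume that $(A_1,\dots,A_p)$ has constant rank $\rho$. Its minors of order $\rho+1$ are multilinear in the vectors $\Psi(A_j)$ formed by all minors of $A_j$, including the empty one. By Proposition \ref{prop:multilinear}, the rank stays equal to $\rho$ if each $A_j(s)$ is replaced by a nearby matrix $A$ with $\Psi(A)\in S_j(s)$. The algebraic set $\{(S,A):\Psi(A)\in S\}$ is a finite union of analytic manifolds on which the projection to $S$ has constant rank; cf.\ \cite[Chapter 9]{BCR}. So, after shrinking, $A_j(s)=\alpha_j(S_j(s),\eta_j(s))$, where $\alpha_j$ is analytic, $\eta_j$ is a continuous map into a ball, and any other choice of the $\eta_j$ gives the same rank. In each member of a countable base choose $N+1$ independent components. When we vary the $\eta_j$, we project the corresponding vectors $c$ orthogonally onto the new kernels. The components then depend analytically on finitely many values of the $\eta_j$. Thus they are independent for an open dense set of $C^1$-maps $\eta_j$, and a generic choice serves all members of the base.

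For $C^1$-matrices we use induction on $p$ and, for fixed $p$, on $d_1$. If $p\le1$ all components vanish, and if $d_1=0$ we omit $s_1$. Let $A_1^-$ be $A_1$ without its last column. By induction, after shrinking, the components of the matrices $A_1^-$ and $(A_k,A_k')$, $k\ge2$, lie in a space $Z$ of dimension at most $N(d_1-1,2d_2,\dots,2d_p)$. Let $c$ be a member of a $C^1$-frame of the kernel of $(A_1,\dots,A_p)$. After shrinking and rescaling, the last entry of $c_1$ is constant. Differentiating $\sum_k A_kc_k=0$ along the fibers of $s_1$ shows that each $A_kc_k$ is locally constant modulo $Z$ on these fibers. For $k\ge2$ they meet a fixed level $s_k=s_k^0$, so locally $A_kc_k\in Z+\operatorname{im}A_k(s_k^0)$. Since $A_1c_1=-\sum_{k\ge2}A_kc_k$, all components lie in a space of dimension at most $\dim Z+\sum_k d_k$.
\end{proof}

\section{Foliations of codimension two}\label{sec:two}

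\subsection{Webs and stresses}
Let $X\subseteq\R^n$ be open, $n\ge3$. A \emph{web} consists of finitely many submersions $\pi_j:X\to\R^2$, the \emph{gates}, and $t_l:X\to\R$, the \emph{wires}. Let $N_j(x)$ be the conormal plane of the fiber of $\pi_j$. We require:
\begin{itemize}
 \item The planes $N_j(x)$ are distinct and the $dt_l(x)$ are pairwise independent.
 \item Each of the relations $N_j\cap N_k=0$, $N_j\cap N_k\subseteq N_i$, and $dt_l\in N_j$ holds everywhere or nowhere.
 \item If $dt_l\in N_j$, written $j\sim l$, then $t_l$ factors through $\pi_j$ and is part of a coordinate system $(t_l,s_j)$ on $\pi_j(X)$.
 \item If $N_j\cap N_k$ is a line which on some open set is spanned by the differential of a $C^1$-function, then $j\sim l$ and $k\sim l$ for some $l$.
\end{itemize}
Any finite family of such submersions can be made into a web by shrinking $X$, discarding repeated foliations, and adding wires. Two gates are called \emph{transversal} if $N_j\cap N_k=0$, \emph{wired} if they have a common wire, and \emph{twisted} otherwise. The level sets of the wires are called \emph{leaves}. The functions $s_j$, $j\sim l$, have pairwise independent differentials on each leaf of $t_l$, and the other gates restrict to submersions on it.

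Let $u=(u_1,\dots,u_N)$ be a list of $C^1$-functions with non-vanishing differentials which contains the wires. After shrinking, a member of the list which factors through two gates factors through a common wire. Let $E$ be the vector space with the formal basis $\dd u_a$. Let $E_j$ and $E_l$ be spanned by those $\dd u_a$ for which $u_a$ factors through $\pi_j$ and $t_l$, respectively. A form $\nu=\sum_a\nu_a\dd u_a$ is a \emph{contact form} at $x$ if the covector $\langle\nu,du\rangle=\sum_a\nu_a\,du_a(x)$ vanishes. Fix a $C^1$-bundle $V_0$ of contact forms on $X$.

\begin{definition}
A \emph{stress} at $x$ is a family of contact forms $\nu_0\in V_0(x)$ and $\nu_j\in E_j$ with $\nu_0+\sum_j\nu_j=0$. A field of stresses is \emph{regular} if $\nu_0$ is $C^1$ and $\nu_j=\sum_a c_{ja}\theta_{ja}$, where $c_{ja}\in C^1(X)$ and the $\theta_{ja}$ are $E_j$-valued contact forms which are $C^1$-functions of $\pi_j$.
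\end{definition}

\begin{theorem}\label{thm:stress}
After shrinking $X$ and appending to $u$ finitely many $C^1$-functions, each of a single wire, there are finitely many regular stresses with the following property. Every continuous stress of the original list is a linear combination of them with continuous coefficients, up to adding to each $\nu_j$ continuous contact forms with values in the enlarged spaces $E_l$, $j\sim l$.
\end{theorem}

The proof occupies the rest of the section. Wires which belong to fewer than two gates play no role and are ignored. We may assume that the stresses form a continuous bundle. Let $M_j(x)$ be its $j$-th projection. Lemma \ref{lem:span} provides a bundle $V_j$ of contact forms on $\pi_j(X)$, and spanning tuples for $\pi_j$. On a generic leaf these satisfy (S2).

\subsection{Amplitudes and gauges}
An \emph{amplitude} on an open subset of a leaf of $t_l$ is a family of continuous sections $\omega_j$ of the dual bundles $V_j^*$, $j\sim l$, such that
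\[
 \sum_{j\sim l}\omega_j(\nu_j)=0\quad\text{for all stresses }\nu .
\]
This is an equation of the type \eqref{eq:linear}. An \emph{$l$-box} is the product of an interval and a ball in $C^1$-coordinates whose first member is $t_l$.

\begin{lemma}\label{lem:amplitude}
After shrinking $X$ there are continuous bundle maps $b_{jl}:V_j\to\R^{r_l}$, $j\sim l$, whose $r_l$ components are amplitudes on every leaf and span the amplitudes on every connected open subset of a generic leaf.
\end{lemma}

\begin{proof}
Consider $r$ continuous families of amplitudes on an $l$-box which are independent on each of its leaves. If $r>N((\dim V_j)_{j\sim l})$, then, by Proposition \ref{prop:rank}, a non-trivial combination annihilates the $M_j(x)$ on an open subset of a generic leaf. By (S2) it vanishes there, and by Lemma \ref{lem:trap} it vanishes on the leaf, a contradiction. So there is a largest $r=r_l$. Shrink $X$ to a box where it is attained.

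Let $\omega$ be an amplitude on a connected open subset of a generic leaf. Choose a trap with rational endpoints in this subset, inside a box from a countable base, which contains the projections of a ball $D$. There are only countably many such choices, so we may assume that the dimension in Lemma \ref{lem:finite} is constant near our leaf. Then $\omega|_D$ extends to a continuous family. By maximality it is a combination of the $r_l$ given amplitudes on $D$, where these are independent by Lemma \ref{lem:trap}. The same lemma extends the identity to the whole domain of $\omega$.
\end{proof}

Put $\hat E=E\oplus\bigoplus_l\R^{r_l}$ and $\hat E_j=E_j\oplus\bigoplus_{l:\,j\sim l}\R^{r_l}$. Lift $\nu\in V_j$ to $\hat\nu=(\nu,(b_{jl}\nu)_l)$, let $\hat V_j\subseteq\hat E_j$ be the bundle of these lifts, and put $\hat V_0=V_0$. The families in $\hat V_0\times\prod_j\hat V_j$ with sum zero are exactly the lifts of the stresses. A form which is a sum of contact forms is a contact form. Therefore
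\begin{equation}\label{eq:intersection}
 \hat E_j\cap\sum_{k\ne j}\hat V_k=\hat M_j(x)\subseteq\hat V_j .
\end{equation}
Here and below such sums include $k=0$.

Let $\mathfrak g_l$ be the space of linear maps $\R^{r_l}\to E_l\oplus\R^{r_l}$, extended by zero to the other summands of $\hat E$. A \emph{gauge} is a map $G=\Id+\sum_l g_l(t_l)$ with small continuous functions $g_l:\R\to\mathfrak g_l$. It fixes $E$ pointwise and preserves each $\hat E_j$, and $G\hat V_j$ is a bundle on $\pi_j(X)$. Define $C^1$-maps $H_l(t_l)\in\R^{r_l}$ by requiring that $G(\R^{r_l})$ consists of contact forms for the list $\hat u=(u,(H_l)_l)$. This is an invertible linear equation for $H_l'$. Then
\begin{equation}\label{eq:covariance}
 \langle G\xi,d\hat u\rangle=\langle\xi_E,du\rangle,\qquad \xi\in\hat E,
\end{equation}
where $\xi_E$ is the component in $E$. After shrinking, and in suitably ordered coordinates, $G\hat V_j$ is the row space of a matrix $\theta_j=(\Id,a_j)$, $a_j=a_j^G$. It suffices to prove the following.

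\begin{proposition}\label{prop:gauge}
There is a gauge for which all $a_j\circ\pi_j$ are $C^1$ on some open set.
\end{proposition}

Indeed, the families in $V_0\times\prod_j G\hat V_j$ with sum zero then form a $C^1$-bundle, and a $C^1$-frame of it consists of regular stresses for $\hat u$. If $\nu$ is a stress for $u$, then $G\hat\nu$ belongs to this bundle. The difference $G\hat\nu_j-\nu_j$ is the sum of the contact forms $G(b_{jl}\nu_j)$, as required in Theorem \ref{thm:stress}.

For every gauge the maps $a_j$ are coupled. In fact, the kernel of the sum map $\bigoplus_{k\ne j}G\hat V_k\to\hat E/\hat E_j$ is isomorphic to the space of stresses, so it has constant dimension. By \eqref{eq:intersection} and Cramer's rule, $G\hat M_j(x)$ is locally spanned by smooth functions of $V_0(x)$ and of the $a_k(\pi_k(x))$, $k\ne j$. At a spanning tuple these spaces span $G\hat V_j$.

\subsection{The linearized equation}
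Fix a gauge and a leaf of $t_l$. We regard a variation $w_j$ of $a_j$ as a linear map $G\hat V_j\to\hat E_j/G\hat V_j$. For families $(w_j)_{j\sim l}$ on the leaf consider the equations
\begin{align}
 &\sum_{j\sim l}w_j(G\hat\nu_j)\in\sum_k G\hat V_k\quad\text{for all stresses }\nu, \label{eq:lin1}\\
 &\langle w_j(\,\cdot\,),\p_s\hat u\rangle=0\quad\text{for all }j\sim l, \label{eq:lin2}
\end{align}
where $\p_s$ refers to the coordinates $(t_l,s_j)$. By \eqref{eq:intersection} this system is of the type \eqref{eq:linear}. By \eqref{eq:covariance}, conjugation with $G$ identifies it with the system for the gauge $\Id$. The latter has the solutions $w_j^g(\hat\nu)=g\,b_{jl}\nu$, $g\in\mathfrak g_l$, which are the derivatives of $a_j^G$ at $G=\Id$.

\begin{lemma}\label{lem:classification}
Let $G=\Id$. On a connected open subset of a generic leaf, every continuous solution of \eqref{eq:lin1} and \eqref{eq:lin2} is of the form $w^g$.
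\end{lemma}

\begin{proof}
By \eqref{eq:lin2}, $\langle w_j(\hat\nu),d\hat u\rangle=\omega_j(\nu)\,dt_l$. By \eqref{eq:lin1}, $\omega$ is an amplitude, so $\omega_j=\zeta\circ b_{jl}$ for a linear functional $\zeta$. After subtracting $w^g$ with $g=\zeta(\cdot)\,\dd t_l$ we have $\omega=0$.

Choose representatives $w_j=(w'_j,w''_j)$, where $w_j'$ takes values in $E_j$. These values are contact forms. By \eqref{eq:lin1}, $\sum_j w_j(\hat\nu_j)=\sum_k\hat\nu'_k$ for some $\nu'_k\in V_k$. Hence the forms $w'_k(\hat\nu_k)-\nu'_k$ are a stress, where $w_k'=0$ unless $k\sim l$. So $w'_j$ maps $\hat M_j(x)$ into $V_j$, and by (S2) and continuity it maps $\hat V_j$ into $V_j$. We may therefore choose the representatives with $w'_j=0$. Then $\nu'$ is a stress, so $\sum_k\hat\nu'_k=0$, and we get $\sum_{j\sim l}w''_j(\hat\nu_j)=0$.

A wire $m\ne l$ belongs to at most one gate $j\sim l$. So the $\R^{r_m}$-component of $w''_j$ vanishes on $\hat M_j(x)$ and hence on $\hat V_j$. The $\R^{r_l}$-components are amplitudes, and Lemma \ref{lem:amplitude} completes the proof.
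\end{proof}

Apply Lemma \ref{lem:span} to $t_l$ and to the linear functionals on $\mathfrak g_l$ given by the entries of the $w_j^g(\pi_j(x))$. After shrinking we find $g^1,\dots,g^q\in\mathfrak g_l$ such that the $w^i=w^{g^i}$ form a basis of $\{w^g\}$ on every piece of a generic leaf. A trap in any leaf is called \emph{rigid} if $w^1,\dots,w^q$ restrict to a basis of the solutions of \eqref{eq:lin1} and \eqref{eq:lin2} on it. On a generic leaf the traps of Lemma \ref{lem:trap} are rigid. By Lemma \ref{lem:finite}, a rigid trap remains rigid on all nearby leaves.

\subsection{Fixing the gauge}
A \emph{gauge condition} consists of a wire $l$, a compact interval $I$ with non-empty interior, and an $\R^q$-valued operator
\[
 K[a](t)=\sum_{j\sim l}\int\kappa_j(t,s)\,a_j(t,s)\,ds
\]
with smooth compactly supported weights, such that $K[w^1](t),\dots,K[w^q](t)$ are independent for all $t\in I$. A gauge $G$ \emph{satisfies} the condition if $K[a^G]$ is $C^1$ on $I$ and the independence persists for the $G$-conjugates of the $w^i$.

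\begin{lemma}\label{lem:existence}
Finitely many gauge conditions can be satisfied simultaneously, provided that the intervals belonging to the same wire are disjoint.
\end{lemma}

\begin{proof}
Let $\mathcal B$ be the product of the spaces $C(I,\R^q)$. Extend $\eta\in\mathcal B$ to $\R$ by a fixed bounded linear operator, for each wire, and put $g_l=\sum_i\eta_{l,i}\,g^i$. The operators $K[a^G]$ define a $C^1$-map $\Phi$ from a neighborhood of $0\in\mathcal B$ to $\mathcal B$. In $D\Phi(0)$, the contribution of a wire to its own conditions is multiplication by an invertible matrix function. The contribution of another wire $m$ is an integral of $\eta_m(t_m(t,s))$ against a continuous weight. Since $\p_s t_m\ne0$, it has a continuous kernel and is compact. Approximate these compact terms by a finite rank operator $S$ with values in the smooth functions. Then $\Phi-S$ is invertible near $0$. Hence there are arbitrarily small $\eta$ for which $\Phi(\eta)-S\eta$, and thus $\Phi(\eta)$, is smooth.
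\end{proof}

\begin{lemma}\label{lem:leaf}
Suppose that $G$ satisfies the condition $(l,I,K)$, and fix a scale. Let $c\in I$ and let $P$ be a rigid trap in an open subset $\Lambda'$ of $\{t_l=c\}$ on which all $a_k$, $k\not\sim l$, are tame. Assume that the support of $\kappa_j$ meets $\{t=c\}$ inside $\Int P_j$. Then, for every motion $t_\de,t'_\de$ of $c$ within $I$ and every $j\sim l$,
\begin{equation}\label{eq:leafbound}
 \sup\{|a_j(t'_\de,s')-a_j(t_\de,s)| : s,s'\in P_j,\ |s-s'|\le\de\}=O(\mu).
\end{equation}
Moreover, if $\varphi$ is a submersion into $\Int P_j$, then $a_j$ is determinate for the motions $(t_\de,\varphi_\de),(t'_\de,\varphi'_\de)$ of $(c,\varphi)$ with $t_\de,t'_\de\in I$.
\end{lemma}

\begin{proof}
Let us first consider only motions of $c$ which satisfy \eqref{eq:leafbound}. Let $w_j$ be the weak$^*$ limit of $(a_j(t'_\de,\cdot)-a_j(t_\de,\cdot))/\mu$ on $P_j$. By Lemma \ref{lem:weak}, for a motion of $(c,\varphi)$,
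\begin{equation}\label{eq:leaflimit}
 \Delta a_j\wto w_j\circ\varphi+\big(\p_s(\lambda a_j)(c,\cdot)\circ\varphi\big)\,h_\varphi,
\end{equation}
where $h_\varphi=\lim(\varphi'_\de-\varphi_\de)/\de$. We claim that $w$ depends only on the velocity. To this end we show that the difference of the limits $w$ for two motions with the same velocity solves \eqref{eq:lin1} and \eqref{eq:lin2} and is annihilated by $K$.

In coordinates $(t_l,z)$ on $X$ put $x=(t_\de,z)$ and $x'=(t'_\de,z)$. Write a continuous stress as $G\hat\nu_k=c_k\theta_k$, where $\theta_0$ is a $C^1$-frame of $V_0$. Since $\sum_k c_k(x')\theta_k(x')=0$,
\[
 \sum_k c_k(x')\,\Delta\theta_k\in\sum_k G\hat V_k(x),
\]
and the right-hand side is a continuous bundle. Pass to weak$^*$ limits in $z$. The terms with $k\not\sim l$, including $k=0$, are determinate, by Lemma \ref{lem:weak}. The others are given by \eqref{eq:leaflimit}. This proves \eqref{eq:lin1} for the difference.

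Next let $v_\de=\hat u(t'_\de,\cdot)-\hat u(t_\de,\cdot)$, using only the members of $\hat u$ which belong to $\hat E_j$. Then $\p_s v_\de\to0$ and $v_\de/\de\to h\,\p_t\hat u$ uniformly, where $h=\lim(t'_\de-t_\de)/\de$. Since $\theta_j\p_s\hat u=0$,
\[
 \big(\theta_j(t'_\de,\cdot)-\theta_j(t_\de,\cdot)\big)\,\p_s\hat u(t'_\de,\cdot)=-\theta_j(t_\de,\cdot)\,\p_s v_\de .
\]
Divide by $\mu$, integrate against a test function $\psi$, and split $\theta_j(t_\de,\cdot)$ as in \eqref{eq:split}. The term with $f^\sharp$ tends to zero. After an integration by parts, the term with $f^\flat$ tends to $\int\p_s(\psi\lambda\theta_j)\,h\,\p_t\hat u\,ds$, which depends only on the velocity. This proves \eqref{eq:lin2} for the difference. Finally, $K[w](c)$ depends only on the velocity, because $K[a]$ and the weights are $C^1$. Rigidity now gives the claim.

It remains to prove \eqref{eq:leafbound}. If it fails for some motion, let $\mu'$ be $\mu$ plus the largest of the left-hand sides. Then $\mu/\mu'\to0$. For the scale $\mu'$ the bound holds and all velocities vanish, so $w=0$ by the claim. Choose $j$ and $s_\de,s'_\de\in P_j$ where the supremum is attained, and apply Lemma \ref{lem:average} at a spanning tuple in $\Lambda'$ over $P$ for $\lim s_\de$. The quotients of the gates $k\not\sim l$ tend to zero, and those of the other gates tend to zero weakly, by \eqref{eq:leaflimit}. Hence $(a_j(t'_\de,s'_\de)-a_j(t_\de,s_\de))/\mu'\to0$, a contradiction.
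\end{proof}

\subsection{Twisted pairs}
Let $j$ and $k$ be twisted. Then $N_j(x)\cap N_k(x)$ is the pull-back under $\pi_k$ of a line $\tau_{jk}(x)$ in $(\R^2)^*$. This line does not factor through $\pi_k$ on any open set. Otherwise, take a small surface which is foliated by curves in fibers of $\pi_j$ and on which $\pi_k$ is a diffeomorphism. The images of the curves are the level sets of a $C^1$-submersion $t$ with $dt\in\tau_{jk}$, so $d(t\circ\pi_k)$ spans $N_j\cap N_k$, contrary to twistedness. It follows that $\tau_{jk}$ is non-constant on every piece of a generic fiber of $\pi_k$.

\begin{definition}
A \emph{plan} for the gate $j$ at $y$ consists of a spanning tuple $(x_a)$ in $\pi_j^{-1}(y)$ and, for each $a$ and each $k$ twisted with $j$, a spanning tuple $(x^k_{ab})_b$ in the fiber of $\pi_k$ through $x_a$ such that
\begin{equation}\label{eq:plan}
 d\pi_k(x^k_{ab})^*\,\tau_{jk}(x_a)\not\subseteq N_i(x^k_{ab})\quad\text{for all } i\ne k .
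\end{equation}
\end{definition}

If $x_a$ and $x^k_{ab}$ vary in their fibers, then $x^k_{ab}$ sweeps out a hypersurface whose conormal is the left-hand side of \eqref{eq:plan}. So \eqref{eq:plan} says that $\pi_i(x^k_{ab})$ depends submersively on these variations.

Let $x_0$ be a generic point. Then there are plans at $\pi_j(x_0)$ with generic $x_a$ and with all points arbitrarily close to $x_0$. Indeed, for $x^k_{ab}$ near $x_a$, condition \eqref{eq:plan} holds by continuity if $N_j\cap N_k\not\subseteq N_i$, and otherwise it means $\tau_{jk}(x^k_{ab})\ne\tau_{jk}(x_a)$. Plans persist at nearby $y$.

\begin{lemma}\label{lem:plan}
Let a plan for $j$ at $y$ be given. Suppose that the gates transversal to $j$ are tame at the $x_a$, and that the gates $i\ne k$ are tame at the $x^k_{ab}$. Then $a_j$ is determinate for a class of motions of $y$, provided that the gates wired with $j$ are determinate for the induced motions of the fiber near the $x_a$.

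If each gate is tame on a dense open subset of a neighborhood of the plan, then a small displacement of the plan, with $y$ fixed, puts all the points in question into these subsets.
\end{lemma}

\begin{proof}
The transversal gates are determinate along the fiber, by Lemma \ref{lem:weak}. So is a twisted gate $k$, by Lemma \ref{lem:average} at $(x^k_{ab})_b$, \eqref{eq:plan}, and Lemma \ref{lem:weak}. Now apply Lemma \ref{lem:average} at $(x_a)$. The last assertion holds because preimages of dense open sets under submersions are dense and open.
\end{proof}

\begin{lemma}\label{lem:twisted}
Let $J$ be the set of all gates whose conormal planes contain the common line of a twisted pair. Every open set $O$ contains a ball $D$ such that, for every gauge and scale, if all gates outside $J$ are tame on $O$, then all gates are tame on $D$.
\end{lemma}

\begin{proof}
The gates in $J$ are pairwise twisted. Let $x_0\in O$ be generic and let $O'$ be the set of points which can be reached from $x_0$ by moving inside $O$ along fibers of gates in $J$. Take a plan near $x_0$ and $j\ne k$ in $J$. By \eqref{eq:plan}, the fibers of $\pi_j$ cross the hypersurface swept out by $x^k_{ab}$. So $O'$ has an interior point. Openness is preserved by sliding along fibers, hence $O'$ is open. Choose $D\ni x_0$ so small that $\overline D\subseteq O'$ and every point of $\pi_j(\overline D)$, $j\in J$, has a plan in $O'$.

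Let $\mu'=\mu+\max_{j\in J}\osc_\de(a_j,\pi_j(\overline D))$ and suppose that $\mu/\mu'\to0$. For $j\in J$ let $Z_j\subseteq O$ be the set where $a_j$ is tame for the scale $\mu'$. By Lemma \ref{lem:average} and (S2), Lemma \ref{lem:Bony} applies with $t=\pi_j$, for each $j\in J$. Since $D\subseteq Z^*$, we get $O'\subseteq Z^*$. Gates wired with a member of $J$ lie outside $J$, so their quotients tend to zero. By Lemma \ref{lem:plan}, $\Delta a_j\to0$ for every motion of a point of $\pi_j(\overline D)$. This is absurd for the pairs which realize the oscillation. Hence $\mu'=O(\mu)$.
\end{proof}

\subsection{Propagation of tameness}
We put the origin at a generic point and write $B_\rho=B(0,\rho)$. After affine changes of the wires, $t_l(0)=0$ and $e_l=\nabla t_l(0)$ is a unit vector. Given $\epsilon>0$, choose $R$ such that on $B_{2R}$ the differentials of all gates and wires are within $\epsilon$ of their values at $0$. If $k\not\sim l$, then $\ker d\pi_k(0)$ is not orthogonal to $e_l$. So there is $\sigma>0$ such that, for small $\epsilon$ and all $\rho\le R$,
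\begin{equation}\label{eq:cap}
 \pi_k\big(B(\pm\rho e_l,\sigma\rho)\big)\subseteq\pi_k(B_\rho)\quad\text{whenever } k\not\sim l .
\end{equation}
We fix $\epsilon$ with $\sqrt\epsilon$ much smaller than $\sigma$.

For each gate choose a plan at $\pi_j(0)$, close to $0$. For each wire $l$ choose a rigid trap $P^l$ in $B_R\cap\{t_l=0\}$ over which lie the tuples $(x_a)$ of all gates $j\sim l$. Then choose $U=B_{\rho_0}$ so small that the plans persist, with this property, at all points of $\pi_j(\overline U)$, and that $P^l$ is a rigid trap in $B_R\cap\{t_l=c\}$ for all $c$ near $I_l=t_l(\overline U)$.

Let $\cG$ be a family of gauge conditions whose intervals, for each wire $l$, are disjoint from each other and from $I_l$. We say that a gate is \emph{controlled} at a point if there are a neighborhood of the point and a finite subfamily of $\cG$ with the following property: for every gauge satisfying the subfamily and every scale for which all gates are tame on $U$, the gate is tame on that neighborhood. A point is controlled if all gates are controlled at it.

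\begin{proposition}\label{prop:dense}
There is a family $\cG$ for which the controlled points are dense in $B_R$.
\end{proposition}

\begin{proof}
Let $W_l=\{z\in B_{2R}:|z|<(1+3\epsilon)|t_l(z)|\}$. By Zorn's lemma choose $\cG$ maximal among the families such that, for each member $(l,I,K)$, every $c\in\Int I$ is the value of $t_l$ at a controlled point of $W_l$. Let $Z^*$ be the interior of the closure of the set of controlled points. It contains $U$. So it is enough to show that $B_\rho\subseteq Z^*$, with $\rho_0\le\rho<R$, implies $x\in Z^*$ for every $x\in\p B_\rho$.

Let $J$ be the set of gates whose fibers are tangent to $\p B_\rho$ at $x$. The other gates are controlled on a dense open set near $x$. By Lemma \ref{lem:average} and (S2), a gate is densely controlled wherever all the others are. This settles the case $|J|\le1$. If $J$ contains a twisted pair, Lemma \ref{lem:twisted} applies.

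In the remaining case $J=\{j:j\sim l\}$ for a wire $l$, and $x$ is parallel to $\nabla t_l(x)$. Then $x\in W_l$. For the appropriate sign choose an $l$-box $O$ with
\[
 B(\pm\rho e_l,\sigma\rho/4)\subseteq O\subseteq B(\pm\rho e_l,\sigma\rho).
\]
If $z\in W_l\cup U$ and $t_l(z)$ is close to $t_l(x)$, then $|z|\le(1+O(\epsilon))\rho$ and $\pm\langle e_l,z\rangle\ge(1-O(\epsilon))\rho$. So $z$ is within $O(\sqrt\epsilon)\rho$ of $\pm\rho e_l$, and hence $z\in O$. By \eqref{eq:cap}, the gates outside $J$ are densely controlled in $O$. Lemma \ref{lem:Bony}, for the gates in $J$ and $t=t_l$, shows that $Z^*\cap O$ is a union of leaves of $O$. It therefore suffices to prove that the values of $t_l$ at controlled points of $W_l\cup U$ are dense near $t_l(x)$.

Suppose that an open interval close to $t_l(x)$ contains no such value. Then it is disjoint from $I_l$ and from the intervals of $\cG$ which belong to $l$. Choose a small $l$-box in $O\cap W_l$, with values of $t_l$ in this interval, on whose closure the gates outside $J$ are controlled. On a generic leaf of it take a rigid trap as in Lemma \ref{lem:trap}. Choose weights supported in its interior such that the $K[w^i]$ are independent. On a short interval $I$ this is a gauge condition and the trap remains rigid. If we add the condition to $\cG$, then, by \eqref{eq:leafbound}, each gate $j\in J$ is controlled on $\Int I\times\Int P_j$. For short $I$ every leaf with value in $\Int I$ then contains a controlled point of $W_l$. This contradicts maximality.
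\end{proof}

\subsection{Proof of Proposition \ref{prop:gauge}}
Let $\cG$ be as in Proposition \ref{prop:dense}. For $c\in I_l$ let $\Lambda'_c$ be the set of points of $B_R\cap\{t_l=c\}$ at which all gates $k\not\sim l$ are controlled. These gates are submersions on the leaf, so $\Lambda'_c$ is open and dense for \emph{every} $c$. Lemma \ref{lem:refine} gives dense open sets $P'_j(c)\subseteq P^l_j$, and the condition $s\in P'_j(c)$ is open in $(c,s)$.

On each leaf there are weights supported in $P'(c)$ for which the matrix $(K[w^i](c))$ is the identity. A fine partition of unity in $c$ yields a gauge condition $(l,I_l,K_l)$ whose weights are supported in $\{(c,s):s\in P'_j(c)\}$.

Let $y\in\pi_j(\overline U)$. Displace its plan so that the gates whose tameness is required in Lemma \ref{lem:plan} are controlled at the respective points. We may also arrange that $(x_a)$ lies over $P'(c)$, $c=t_l(y)$, for each wire $l$ of $j$. For each such wire, Lemma \ref{lem:refine} provides a rigid trap in $\Lambda'_c$ over which $(x_a)$ lies and whose interior contains the supports of the weights on that leaf. By Lemma \ref{lem:finite} it is a rigid trap in a relatively compact part of $\Lambda'_c$.

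All these properties persist near $y$. Cover the compact sets $\pi_j(\overline U)$ by finitely many such neighborhoods. Control has then been used only on compact sets, so only a finite subfamily of $\cG$ is involved. By Lemma \ref{lem:existence} there is a gauge which satisfies this subfamily and all conditions $(l,I_l,K_l)$.

For this gauge let $\mu=\de+\max_j\osc_\de(a_j,\pi_j(\overline U))$. All gates are tame on $U$, and hence wherever control was used. Consider the motions of a point $y$ within $\pi_j(\overline U)$. They move $t_l(y)$ within $I_l$ for each wire $l$ of $j$. By Lemma \ref{lem:leaf}, the gates wired with $j$ are determinate for the induced motions of the fiber. By Lemma \ref{lem:plan}, $a_j$ is determinate. Lemma \ref{lem:criterion} shows that $a_j$ is $C^1$ on $\pi_j(U)$. This proves Proposition \ref{prop:gauge} and Theorem \ref{thm:stress}. \qed

\section{Analytic solutions}\label{sec:analytic}

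\begin{theorem}\label{thm:main}
Let $X\subseteq\R^n$ be open and non-empty. Let $u\in C^1(X,\R^N)$ solve a finite system of conditions of the form
\begin{equation}\label{eq:system}
 P(x,u(x))=0,\qquad \rank\,(du_a(x))_{a\in A}\le r_A,
\end{equation}
where each $P$ is a polynomial in $u$ with real analytic coefficients, $A\subseteq\{1,\dots,N\}$, and $r_A\le2$. Then for every $\epsilon>0$ there is a real analytic solution of \eqref{eq:system} on some open subset of $X$ whose $C^1$-distance from $u$ is less than $\epsilon$.
\end{theorem}

We may assume $n\ge3$, by adding variables and restricting to a slice at the end. After shrinking, each $(u_a)_{a\in A}$ has constant rank. We choose a web such that $(u_a)_{a\in A}$ factors through a gate if this rank is two, and through a wire if it is one. By adding gates we arrange that every wire belongs to some gate.

\subsection{A field of germs}
We construct a nested sequence of balls, each with closure inside the previous one, which shrink to a point $x_0$. At the same time we construct a countable field $\cC$ of continuous germs at $x_0$. We start with the coordinates, $u$, the gates, the wires, and the coefficients of the polynomials $P$. Each step performs one of the following tasks on functions which are already present.
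\begin{itemize}
 \item Adjoin a sum, a difference, a product, or the partial derivatives of a $C^1$-function.
 \item Shrink so that a given function vanishes identically or nowhere. In the second case adjoin its reciprocal.
 \item Apply Lemma \ref{lem:span}, Proposition \ref{prop:multilinear}, or Theorem \ref{thm:stress}, if the hypotheses hold on the current ball, and adjoin the finitely many functions in the conclusion.
\end{itemize}
There are countably many tasks, and we schedule each of them infinitely often. A non-zero element of $\cC$ does not vanish at $x_0$.

Let $\cK\subseteq\cC$ be the subfield of $C^1$-germs and $\Bbbk$ the subfield of constants. Let $\cK_j$, $\cC_j$, $\cK_l$, $\cC_l$ be the subfields of germs which factor through $\pi_j$ or $t_l$. Let $\cK_0$ be the differential field generated by the coordinates and the coefficients of the $P$. It consists of analytic germs.

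\begin{lemma}\label{lem:independent}
\emph{(1)} Elements of $\cK$ which are linearly independent over $\cK_j$ are linearly independent over $\cC_j$.

\emph{(2)} Transcendence bases of the extensions $\cC_l/\cK_l$ are jointly algebraically independent over $\cK$.
\end{lemma}

\begin{proof}
(1) Apply Lemma \ref{lem:span} to the vector formed by the elements. A relation over $\cC_j$ shows that the $C^1$-bundle $V$ is proper. So it is annihilated by a non-zero covector with entries in $\cK_j$.

(2) A polynomial relation is multilinear in the vectors $\Psi_l$ of monomials in the respective bases. If it is non-trivial, one of the spaces $S_l$ in Proposition \ref{prop:multilinear} is proper. This gives a non-trivial relation over $\cK_l$.
\end{proof}

\subsection{An integrable system of contact forms}
From now on $\dd$ is the K\"ahler differential of $\cK$ over $\Bbbk$, and $\Omega=\cC\otimes_\cK\Omega_{\cK/\Bbbk}$. The \emph{contact forms} are the elements of $\Omega$ annihilated by the true partial derivatives $\cK\to\cC$. They form a complement to the span of the $\dd x_i$. Let $\Theta_j$, $\Xi_l$, and $\Theta_0$ be the spaces of contact forms in the spans of $\dd\cK_j$, $\dd\cK_l$, and $\dd\cK_0$. The space $\Theta_0$ is spanned by the forms $\dd f-\sum_i f_{x_i}\dd x_i$, $f\in\cK_0$. Their differentials lie in the exterior ideal generated by $\Theta_0$.

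Consider all identities
\begin{equation}\label{eq:identity}
 \theta_0+\sum_j\sum_a c_{ja}\theta_{ja}=0
\end{equation}
in $\Omega_{\cK/\Bbbk}$, where $\theta_0\in\Theta_0$, the $\theta_{ja}\in\Omega_{\cK_j/\Bbbk}$ are contact forms, and for each $j$ the $c_{ja}\in\cK$ are linearly independent over $\cK_j$. Let $\cI_j\subseteq\Theta_j$ be spanned by all $\theta_{ja}$ which occur in such identities and by the $\Xi_l$ with $j\sim l$. Put $\cI=\Theta_0+\sum_j\cI_j$.

\begin{lemma}\label{lem:Frobenius}
\emph{(1)} If $\nu_j\in\Theta_j$ and $\sum_j\nu_j\in\cI$, then $\nu_j\in\cI_j$ for all $j$.

\emph{(2)} For every identity \eqref{eq:identity}, the forms $\dd\theta_{ja}$ lie in the exterior ideal generated by $\cI$.
\end{lemma}

\begin{proof}
(1) We may assume that $\sum_j\nu_j\in\Theta_0$. Write the forms in terms of a finite list of non-constant germs. The linear relations in $\Omega$ between their differentials are spanned by relations with coefficients in $\cK$, and these are contact forms in the sense of Section \ref{sec:two}. Let $V_0$ be spanned by them and by the generators of $\Theta_0$ which occur. Then the $\nu_j$ are part of a continuous stress. Each regular stress in Theorem \ref{thm:stress} gives an identity \eqref{eq:identity}, after we express its coefficients in a basis over $\cK_j$. So the theorem says that $\nu_j\in\cI_j$.

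(2) Put $\omega_j=\sum_a c_{ja}\dd\theta_{ja}$. Differentiation of \eqref{eq:identity} gives $\sum_j\omega_j\equiv0$ modulo $\cI$. If $C^1$-functions satisfy $\sum f\,dg=0$, then $\sum df\wedge dg=0$, as one sees in the sense of distributions. So $\omega_j$ vanishes on pairs of true partial derivatives. Writing $\pi_j=(y_1,y_2)$, we obtain
\[
 \omega_j=\alpha_{j1}\wedge\dd y_1+\alpha_{j2}\wedge\dd y_2+\beta_j,\qquad \alpha_{j1},\alpha_{j2}\in\Theta_j,\quad \beta_j\in\textstyle\bigwedge^2\Theta_j .
\]
Contract $\sum_j\omega_j$ with the true partial derivatives. By (1) we get $\alpha_{j1},\alpha_{j2}\in\cI_j$. Hence $\sum_j\beta_j\equiv0$ modulo $\cI$. By (1) again, the spaces $\Theta_j/\cI_j$ are independent in $\Omega/\cI$. So each $\beta_j$, and thus $\omega_j$, lies in the ideal generated by $\cI_j$. Both $\cI_j$ and the $\dd\theta_{ja}$ are defined over $\cC_j$, and the $c_{ja}$ are independent over $\cC_j$, by Lemma \ref{lem:independent}. Therefore each $\dd\theta_{ja}$ lies in this ideal.
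\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
We use Riquier's existence theorem in the following form; see \cite[Chapters VIII and IX]{Ritt}. Let $\mathfrak p$ be a prime differential ideal over a differential field of real analytic germs at $x_0$. Fix a characteristic set with respect to the usual orderly ranking. Suppose that $\mathfrak p$ has a real formal power series solution at $x_0$ for which no initial or separant vanishes at $x_0$. Then it has a convergent real solution with the same $1$-jet. One keeps the parametric derivatives up to a large order and sets the others equal to zero.

By Lemma \ref{lem:Frobenius}(1), $\Omega/\cI$ has a basis which consists of the $\dd x_i$ and of contact forms
\begin{equation}\label{eq:basis}
 \dd f-\sum_i\frac{\p f}{\p y_i}\,\dd y_i,\qquad\text{with } f\in\cK_j,\ y=\pi_j,\quad\text{or}\quad f\in\cK,\ y=x,
\end{equation}
and whose members of the first kind form bases of the $\Theta_j/\cI_j$. In each form \eqref{eq:basis} replace the coefficients $\p f/\p y_i$ by rational numbers close to their values at $x_0$. The changes lie in the span of finitely many basis elements, which we take large enough to contain all $\dd x_i$, $\dd\pi_j$, and $\dd u_a$. On this span the change of basis has a matrix close to the identity at $x_0$. So the new forms and the $\dd x_i$ are again a basis.

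Let $D_1,\dots,D_n$ be the derivations of $\cK$ which annihilate $\cI$ and the new forms and satisfy $D_ix_k=\de_{ik}$. The values $(D_iu_a)(x_0)$ are as close as we like to the true partial derivatives. Modulo the annihilated forms, $\dd\cK_j$ lies in the span of $\dd\pi_j$, and $\dd\cK_l$ in the span of $\dd t_l$. Hence
\begin{equation}\label{eq:formalrank}
 \rank\,(D_iu_a)_{i\le n,\,a\in A}\le r_A .
\end{equation}

The annihilated forms are defined over the field $\cK^+$ generated by $\cK$ and the $\cC_l$, since $\Xi_l$ is spanned by the forms $\dd f-f'\dd t_l$, $f\in\cK_l$. So $D_i\cK\subseteq\cK^+$. Extend $d/dt_l:\cK_l\to\cC_l$ to a derivation $\p_l$ of $\cC_l$. By Lemma \ref{lem:independent}(2), $D_i$ extends to a derivation of $\cK^+$ such that $D_if=(\p_lf)\,D_it_l$ for all $f\in\cC_l$ and all $l$.

These derivations commute. Indeed, $[D_i,D_k]$ annihilates the coordinates, and the last formula gives $[D_i,D_k]f=(\p_lf)\,[D_i,D_k]t_l$ for $f\in\cC_l$. In particular, it annihilates $\Xi_l$. For a form $\theta\in\Omega_{\cK/\Bbbk}$ annihilated by the $D_i$ we have $\theta([D_i,D_k])=-\dd\theta(D_i,D_k)$. This is zero for the generators of $\Theta_0$, for the $\theta_{ja}$ by Lemma \ref{lem:Frobenius}(2), and for the new forms, which are closed. So $[D_i,D_k]$ vanishes on $\cK$, and then on $\cK^+$.

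Thus $(\cK^+,D_1,\dots,D_n)$ is a differential field. It extends $\cK_0$, because the $D_i$ annihilate $\Theta_0$. Let $\mathfrak p$ be the prime differential ideal of the tuple $u$ over $\cK_0$. It contains the polynomials $P$ and, by \eqref{eq:formalrank}, the minors which express the rank conditions. Evaluation at $x_0$ embeds $\cK^+$ into $\R$. Hence $\sum_\alpha(D^\alpha u)(x_0)(x-x_0)^\alpha/\alpha!$ is a formal solution of $\mathfrak p$, and no differential polynomial outside $\mathfrak p$ vanishes on it at $x_0$. Riquier's theorem gives an analytic solution with the same $1$-jet. It is $C^1$-close to $u$ on a small neighborhood of $x_0$. \qed

\subsection{Superpositions}

\begin{theorem}\label{thm:scheme}
Let $F$ be real analytic on an open set $X\subseteq\R^n$ and represented by \eqref{eq:scheme} with $g_k$ of class $C^1$. Then each point of a dense open subset of $X$ has a neighborhood on which $F$ is represented by the same scheme with real analytic $g_k$.
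\end{theorem}

\begin{proof}
It suffices to find one such neighborhood in any given open subset. Shrink so that each map $(u_{a(k)},u_{b(k)})$ has constant rank $r_k$. Then $u$ solves the system which consists of the equations $u_i=x_i$ and $u_N=F(x)$, the prescribed additions, and the conditions $\rank(du_{a(k)},du_{b(k)},du_k)\le r_k$. Let $\tilde u$ be an analytic solution which is $C^1$-close to $u$, by Theorem \ref{thm:main}. Then $(\tilde u_{a(k)},\tilde u_{b(k)})$ has rank exactly $r_k$. By the analytic rank theorem, $\tilde u_k$ is locally an analytic function of $\tilde u_{a(k)}$ and $\tilde u_{b(k)}$.
\end{proof}

We combine this with Hilbert's count of derivatives \cite{Hilbert}, \cite{Ostrowski}. In an analytic superposition, the derivatives of $F$ of orders $1,\dots,d$ are polynomials in the derivatives of the $g_k$ of these orders. The polynomials have rational coefficients and depend only on the scheme.

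\begin{corollary}\label{cor:polynomial}
Let $n\ge3$, $d\ge1$, and let $F$ be a polynomial of degree $d$ in $n$ variables whose $\binom{d+n}{n}$ coefficients are algebraically independent over $\Q$. The least number $L$ of $C^1$-functions $g_k$ in a superposition which represents $F$ on some open set satisfies
\[
 \frac{\binom{d+n}{n}-1}{\binom{d+2}{2}-1}\le L\le4\binom{d+n-2}{n-2}.
\]
\end{corollary}

\begin{proof}
By Theorem \ref{thm:scheme} we may assume that the $g_k$ are analytic. At a rational point the derivatives of $F$ of orders $1,\dots,d$ are algebraically independent, which gives the lower bound. For the upper bound write $F$ as a polynomial in $x_3,\dots,x_n$ with coefficients depending on $x_1,x_2$. Each term requires at most four functions: one for the coefficient, one for the monomial, a product, and a sum.
\end{proof}

\begin{corollary}\label{cor:Kolmogorov}
Let $p_\alpha$, $\alpha\in\mathbb N^n$, be distinct primes and consider the entire function
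\[
 F_n(x)=\sum_\alpha e^{-\sqrt{p_\alpha}}\,\frac{x^\alpha}{\alpha!}.
\]
On no open set is $F_3$ a superposition of $C^1$-functions of two variables. On no open set is $F_2$ a superposition of $C^1$-functions of one variable and addition.
\end{corollary}

\begin{proof}
Otherwise there is an analytic superposition of the same kind, by Theorem \ref{thm:scheme}. The number of derivatives of the $g_k$ up to order $d$ is $O(d^{n-1})$. So, for large $d$, the derivatives of $F_n$ satisfy a non-trivial polynomial equation with rational coefficients on an open set, and hence at the origin. But the numbers $e^{-\sqrt{p_\alpha}}$ are algebraically independent, by the Lindemann--Weierstrass theorem.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Aczel} J.~Acz\'el, \emph{Lectures on functional equations and their applications}, Academic Press, New York, 1966.

\bibitem{Arnold} V.~I. Arnold, \emph{On functions of three variables}, Dokl. Akad. Nauk SSSR \textbf{114} (1957), 679--681.

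\bibitem{Beloshapka} V.~K. Beloshapka, \emph{Analytic complexity of functions of two variables}, Russ. J. Math. Phys. \textbf{14} (2007), 243--249.

\bibitem{BCR} J.~Bochnak, M.~Coste, and M.-F. Roy, \emph{Real algebraic geometry}, Springer, Berlin, 1998.

\bibitem{Bony} J.-M. Bony, \emph{Principe du maximum, in\'egalit\'e de Harnack et unicit\'e du probl\`eme de Cauchy pour les op\'erateurs elliptiques d\'eg\'en\'er\'es}, Ann. Inst. Fourier \textbf{19} (1969), 277--304.

\bibitem{Fridman70} B.~L. Fridman, \emph{An estimate of the dimension of the null spaces of linear superpositions}, Math. USSR-Sb. \textbf{11} (1970), 101--114.

\bibitem{Fridman72} B.~L. Fridman, \emph{A nowhere dense space of linear superpositions of functions of several variables}, Math. USSR-Izv. \textbf{6} (1972), 807--837.

\bibitem{Henkin} G.~M. Henkin, \emph{Linear superpositions of continuously differentiable functions}, Dokl. Akad. Nauk SSSR \textbf{157} (1964), 288--290.

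\bibitem{Hilbert} D.~Hilbert, \emph{Mathematical problems}, Bull. Amer. Math. Soc. \textbf{8} (1902), 437--479.

\bibitem{Jarai} A.~J\'arai, \emph{Regularity properties of functional equations in several variables}, Springer, New York, 2005.

\bibitem{Kolmogorov} A.~N. Kolmogorov, \emph{On the representation of continuous functions of many variables by superposition of continuous functions of one variable and addition}, Dokl. Akad. Nauk SSSR \textbf{114} (1957), 953--956.

\bibitem{Ostrowski} A.~Ostrowski, \emph{\"Uber Dirichletsche Reihen und algebraische Differentialgleichungen}, Math. Z. \textbf{8} (1920), 241--298.

\bibitem{PereiraPirio} J.~V. Pereira and L.~Pirio, \emph{An invitation to web geometry}, arXiv:1107.0595.

\bibitem{Ritt} J.~F. Ritt, \emph{Differential algebra}, Amer. Math. Soc. Colloq. Publ., vol.~33, 1950.

\bibitem{Vitushkin54} A.~G. Vitushkin, \emph{On Hilbert's thirteenth problem}, Dokl. Akad. Nauk SSSR \textbf{95} (1954), 701--704.

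\bibitem{Vitushkin64} A.~G. Vitushkin, \emph{A proof of the existence of analytic functions of several variables not representable by linear superpositions of continuously differentiable functions of fewer variables}, Dokl. Akad. Nauk SSSR \textbf{156} (1964), 1258--1261.

\bibitem{Vitushkin04} A.~G. Vitushkin, \emph{On Hilbert's thirteenth problem and related questions}, Russian Math. Surveys \textbf{59} (2004), no.~1, 11--25.

\bibitem{VitushkinHenkin} A.~G. Vitushkin and G.~M. Henkin, \emph{Linear superpositions of functions}, Russian Math. Surveys \textbf{22} (1967), no.~1, 77--125.

\end{thebibliography}

\end{document}
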